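\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The exact exponent of decorrelation for the L\'evy transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prokaj showed that the L\'evy transformation is strongly mixing exactly when the covariation of a Brownian motion with its $n$th iterate tends to zero, and that this happens if the iterates approach zero fast enough at time one. Ling recently proved that the transformation is exact. We determine the speed of both convergences. On a compact time interval in $(0,\infty)$, almost surely, the increments of the covariation are $O(n^{-1+\eps})$, and at every time one of the first $n$ iterates is within $O(n^{-1+\eps})$ of zero. In both statements the exponent $-1$ is optimal.
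\end{abstract}

\section{Introduction}

Let $\beta$ be the coordinate process under the Wiener measure $\P$, with its usual filtration $(\F_t)$. The L\'evy transformation $\T\beta=\int_0^\cdot\sgn(\beta_s)\,d\beta_s$ preserves $\P$. We write $\beta^k=\T^k\beta$, call $k$ the \emph{level}, and denote the local time of $\beta^k$ at zero by $L^k$, so that $\beta^{k+1}=|\beta^k|-L^k$. Put
\[
 h^n_t=\prod_{k<n}\sgn\beta^k_t,\qquad
 X_n(t)=\langle\beta,\beta^n\rangle_t=\int_0^th^n_s\,ds,\qquad
 Z_n(t)=\min_{k<n}|\beta^k_t|.
\]

The question whether $\T$ is ergodic is recorded in \cite{RY}. Dubins and Smorodinsky \cite{DS} treated a discrete analogue. Malric proved that the zeros of the iterates are dense in time \cite{M03} and that almost every orbit is dense \cite{M12}. Prokaj \cite{P13} proved that $\T$ is strongly mixing if and only if $X_n(t)\to0$ in probability for all $t$. He also proved that this holds if $nZ_n(1)$ is tight, or merely if $\liminf Z_{n+1}(1)/Z_n(1)<1$ almost surely, and in \cite{P14} he strengthened the conclusion to exactness. Ling \cite{Ling} verified the ratio condition, so $\T$ is exact. These papers give no speed of convergence.

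We find the optimal exponent in Prokaj's criterion. If $0<a<b$ and $\eps>0$, then almost surely, for all large $n$,
\[
 |X_n(t)-X_n(s)|\le n^{-1+\eps}\sqrt{t-s}\qquad\text{for all }a\le s<t\le b,
\]
while a fixed increment is rarely much smaller than $1/n$ (Theorem~\ref{thm:X}). We also show that $\max_{[a,b]}Z_n=n^{-1+o(1)}$ (Theorem~\ref{thm:Z}). Thus the exponent in Prokaj's tightness hypothesis is attained at all times simultaneously. This gives the exact exponent in Malric's theorem on zeros.

From \cite{P13} we take the idea of reflecting the path at a zero of one level while the lower levels are away from zero. From \cite{Ling} we take the use of an exponential time, the view of successive levels as cutting an interval, and the ergodicity of $\T$, which is used once. Two further ingredients are needed. Local time at one level can be resampled without disturbing the lower levels, and this makes the cuts nearly uniform. Moreover, under uniform cuts a weight of the form $\sqrt{uv}$ decreases on the set of times that no reflection reaches.

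Section~\ref{sec:results} states the results and the intermediate steps. The proofs are in Section~\ref{sec:proofs}.

\section{Results and tools}\label{sec:results}

\subsection{Main results}

\begin{theorem}\label{thm:X}
\textup{(i)} Let $0<a<b$ and $\eps>0$. Almost surely, for all large $n$,
\[
 \sup_{a\le s<t\le b}\frac{|X_n(t)-X_n(s)|}{\sqrt{t-s}}\le n^{-1+\eps}.
\]
\textup{(ii)} For $0\le s<t$ there is $C_{s,t}$ such that, for all $\gamma>0$,
\[
 \limsup_{n\to\infty}\P\bigl(|X_n(t)-X_n(s)|\le\gamma/n\bigr)\le C_{s,t}\sqrt\gamma .
\]
In particular, $\log|X_n(t)-X_n(s)|/\log n\to-1$ in probability for $0<s<t$.
\end{theorem}

As long as none of the levels $j,\dots,k-1$ vanishes, $\beta^j$ and $\beta^k$ have the same increments up to a fixed sign. We use this without further comment. At a time $t$ when no level below $n$ vanishes, set
\[
 u_n(t)=\min\{|\beta^k_t|:k<n,\ h^k_t\beta^k_t>0\},\qquad
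 v_n(t)=\min\{|\beta^k_t|:k<n,\ h^k_t\beta^k_t<0\},
\]
with $\min\emptyset=\infty$. The next zero of a level below $n$ occurs when $\beta-\beta_t$ leaves $(-u_n(t),v_n(t))$. The \emph{gap} $G_n=u_n+v_n$ is constant between such zeros.

\begin{theorem}\label{thm:Z}
Let $0<a<b$ and $\eps,p>0$. Almost surely, for all large $n$,
\[
 n^{-1-\eps}\le\max_{a\le t\le b}Z_n(t)\le n^{-1+\eps},
\]
and $\{t\in[a,b]:G_n(t)>n^{-1+\eps}\}$ has Lebesgue measure at most $n^{-p}$.
\end{theorem}

\begin{corollary}\label{cor:zeros}
Almost surely, the longest subinterval of $[a,b]$ containing no zero of $\beta^0,\dots,\beta^{n-1}$ has length $n^{-2+o(1)}$.
\end{corollary}

\begin{remark}
One would like to have $\|X_n(1)\|_2\le C/n$. We do not prove this. The factor $n^\eps$ remains, and the random index from which Theorem~\ref{thm:Z} holds comes from the ergodic theorem, with no tail bound. For this reason Theorem~\ref{thm:X}(i) is an almost sure statement and excludes $a=0$.
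\end{remark}

\subsection{Runs and pieces}

An event depending on a large integer $n$ holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-p})$ for every $p$, uniformly in the parameters that vary with $n$. We write $A\prec B$ if $A\le n^\eps B$ w.o.p.\ for every $\eps>0$. In Subsections~\ref{sec:first} and~\ref{sec:Z} the large integer is called $m$. Let
\[
 K_n(t,r)=\#\{k<n:|\beta^k_t|\le r\}.
\]

\begin{proposition}\label{prop:count}
Fix $a,\eps>0$. W.o.p., $K_k(t,r)\le n^\eps(1+kr)$ for all $k\le n$, $r>0$ and $t\in[a,n]$.
\end{proposition}

Next we decompose the time after a stopping time $s$. The only \emph{$0$-piece} is $[s,\infty)$. In general a $k$-piece is an interval $[S,S')$ that contains no zero of a level below $k$ and ends at the next such zero. It is split as follows. At the first zero $R$ of $\beta^k$ in the piece a \emph{run} of level $k$ and size $p=Z_k(R)$ begins. It ends when $|\beta^k|$ reaches $p$. If the piece is not over, the next run begins at the next zero of $\beta^k$ in the piece, and so on. Runs are closed on the left and open on the right. The remaining nonempty intervals are $(k+1)$-pieces, the \emph{children} of $[S,S')$.

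A run of level $0$ lasts forever. Any other run ends its piece with probability at least $1/2$. Hence $[s,\infty)$ is partitioned into finitely many $n$-pieces and runs of level below $n$. Restarting the construction inside an $n$-piece does not change the later runs of these levels.

The integral of $h^n$ over a run has a symmetric law, by Prokaj's reflection. The main work is to show that the pieces take little time.

\begin{proposition}\label{prop:cover}
There is an absolute constant $C$ with the following property. Fix $0<a<b$ and a small $\eps>0$. Start the construction at $s\in[a,b]$, and let $0<\tau\le1$. W.o.p., the times $t\in[s,s+\tau]$ that lie in an $n$-piece and satisfy
\begin{equation}\label{eq:adm}
 G_k(t)\le n^\eps/k\qquad\text{for all }n^\eps\le k\le n
\end{equation}
have Lebesgue measure at most $n^{-1+C\eps}\sqrt\tau$.
\end{proposition}

\section{Proofs}\label{sec:proofs}

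\subsection{General results}

A \emph{chain} with $m$ levels, started at $x\in\mathbb R^m$, consists of a Brownian motion $Y^0$ from $x_0$ and the processes $Y^{k+1}=x_{k+1}+\int_0^\cdot\sgn(Y^k)\,dY^k$. We use $L^k$, $Z_k$ and so on for chains too. Given the past at a finite stopping time, the future of $(\beta^0,\dots,\beta^{m-1})$ is a chain. The constants in this subsection are absolute.

Fix a level $j$, a size $\delta>0$ and an integer $N\ge100$. A \emph{probe} begins at a zero of $Y^j$ where $Z_j\ge2\delta$, and ends when $|Y^j|=\delta$. Take the first $N$ successive probes. Let $\vartheta$ be the end of the last one, $d$ their total duration, and $\xi$ the total increase of $L^j$ in them. The \emph{outline} is the trajectory of $(Y^0,\dots,Y^j)$ with these probes cut out and the cuts marked. We may impose a further condition on the beginning of a probe, provided it depends only on the outline so far.

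Let $\bar Y^{j+1}$ be $Y^{j+1}$ plus the local time collected in the probes so far. Outside the probes it is a function of the outline. For $k>j$ put $s_k=\prod_{j<i<k}\sgn x_i$ and $\bar Y^k=x_k+s_k(\bar Y^{j+1}-x_{j+1})$. If $t\ge\vartheta$ and no level strictly between $j$ and $k$ has vanished by time $t$, then
\begin{equation}\label{eq:shift}
 Y^k_t=\bar Y^k_t-s_k\xi .
\end{equation}

\begin{lemma}\label{lem:probe}
We have $\P(\xi>2N\delta)\le e^{-cN}$. If $\tau\ge2\delta^2$, there are a number $c_0>0$ and a probability density $g$ such that, for $\psi\ge0$,
\[
 \E[e^{-d/\tau}\psi(\xi)\mid\text{outline}]=c_0\int\psi g .
\]
With $\sigma=\delta\sqrt N$ we have $g\le C/\sigma$. For $1\le R\le\sqrt N/10$ and $|y-y'|\le\sigma/R$,
\begin{equation}\label{eq:g}
 |g(y)-g(y')|\le CR\,\frac{|y-y'|}{\sigma}\,g(y')+\frac C\sigma e^{-cR^2}.
\end{equation}
The same bound holds for $g\I_{[0,\lambda]}$ if $\lambda\ge2N\delta$.
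\end{lemma}

\begin{proof}
No lower level vanishes in a probe. So the values of $Y^0,\dots,Y^j$ at its end are determined by their values at its beginning and the exit sign. By the strong Markov property and symmetry, the paths of $|Y^j|$ in the probes are independent, identically distributed, and independent of the outline. If fewer than $N$ probes occur, we complete the list with unused independent copies and set $\vartheta=\infty$.

Without discounting, $\xi$ is gamma with shape $N$ and scale $\delta$, which gives the first claim. Put $\nu=\sqrt{2/\tau}$. For a Brownian motion $W$ from zero with local time $L$, the process
\[
 e^{-t/\tau-\theta L_t}\bigl(\cosh\nu W_t+\theta\nu^{-1}\sinh\nu|W_t|\bigr),\qquad\theta\ge0,
\]
is a local martingale. Hence $\E e^{-d/\tau-\theta\xi}=(\cosh\nu\delta+\theta\nu^{-1}\sinh\nu\delta)^{-N}$. Thus $g$ is the gamma density with shape $N$ and scale $\delta'=\nu^{-1}\tanh\nu\delta\in[\delta/2,\delta]$. It satisfies $g\le C/\sigma$. Within $2R\sigma$ of its mean, $|g'/g|=|(N-1)/y-1/\delta'|\le CR/\sigma$. Farther than $R\sigma$ from its mean, $g\le Ce^{-cR^2}/\sigma$. This gives \eqref{eq:g} and its truncated version.
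\end{proof}

Level $j$ is \emph{$\lambda$-young} at time $t$ if $\min_{[0,t]}|Y^j|\le\lambda$ and $L^j_t\le\lambda$. Put
\[
 d\hat L^j_t=\sum_{k>j}\I\{\text{no level strictly between $j$ and $k$ has vanished by time $t$}\}\,dL^k_t .
\]

\begin{lemma}\label{lem:young}
For $\lambda,H>0$,
\[
 \E\int_0^H\I\{j\text{ is $\lambda$-young}\}\,d\hat L^j
 \le C\lambda\log(2+\sqrt H/\lambda)\;\P\bigl(\min_{[0,H]}|Y^j|\le\lambda\bigr).
\]
\end{lemma}

\begin{proof}
Let $W=Y^{j+1}-x_{j+1}$. As long as level $k$ contributes to $\hat L^j$, its zeros are the visits of $W$ to $y_k=-s_kx_k$. Consider the levels with $y_k\ge0$; the others are treated symmetrically. Such a level contributes only if $y_k$ is smaller than every nonnegative $y_l$ with $j<l<k$. Call these positions $z_1<z_2<\cdots$. The local time at $z_i$ counts at most until $W$ hits $z_{i+1}$.

Let $z(t)$ be the largest $z_i$ hit by time $t$, or $z_1$ if there is none. The process $Q=z(\cdot)+|W-z(\cdot)|$ is continuous. By Tanaka's formula it is a martingale plus an increasing process, and the latter dominates this half of $\hat L^j$. Also $Q_t-Q_s\le3\sup_{[s,t]}|W-W_s|$ for $s<t$. The Burkholder--Davis--Gundy inequality therefore gives
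\[
 \E[\hat L^j_{S'}-\hat L^j_S]\le C\,\E\sqrt{S'-S}
\]
for bounded stopping times $S\le S'$.

Level $j$ is $\lambda$-young on a stochastic interval. Given the past at its beginning, its length is dominated by the time a Brownian motion needs to hit $2\lambda$. So the length exceeds $t$ with probability at most $2\lambda/\sqrt t$. Truncating at $H$ and integrating gives the claim.
\end{proof}

The next lemma says that, from any starting point, the lower levels are seldom extremely close to zero when a given level vanishes.

\begin{lemma}\label{lem:sep}
For a chain with $m$ levels, $k<m$ and $0<r\le1$,
\[
 \E\int_0^1\I\{Z_k\le r\}\,dL^k\le Cm^2r^{1/54}.
\]
\end{lemma}

\begin{proof}
For small $\lambda>0$ put
\[
 b_l(\lambda)=\int_0^1\I\{Z_l\le2\lambda^9\}\,dL^l,\qquad
 p_k(\lambda)=\P\bigl(\max_{l\le k}b_l(\lambda)>\lambda\bigr),\qquad \mu=\lambda^{3/2}.
\]
We show that
\begin{equation}\label{eq:cascade}
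 p_k(\lambda)\le p_{k-1}(\mu)+Cm^3\lambda^{1/3}.
\end{equation}
At each level $j$ use $N=\lceil\mu^{-8}\rceil$ probes of size $\mu^9$, with $\tau=1$. Then $\sigma\ge\lambda^{15/2}$. Assign a time $t$ counted in $b_l(\lambda)$ to the highest level $j<l$ that has been within $2\lambda^9$ of zero by time $t$. Then $Z_{j+1}(t)\le2\lambda^9$, and no level between $j$ and $l$ has vanished.

For $t\ge\vartheta_j$, by \eqref{eq:shift}, $dL^l$ is the local time of $\bar Y^l$ at $s_l\xi_j$. We integrate over $\xi_j$ by Lemma~\ref{lem:probe} and use the occupation density formula. The mean contribution of these times, for given $j$ and $l$, is at most
\[
 e\|g\|_\infty\,\E\int_0^\infty e^{-t}\I\{Z_{j+1}(t)\le2\lambda^9\}\,dt\le Cm\lambda^{3/2}.
\]

Before $\vartheta_j$, the local time $L^j$ grows outside the probes only where $Z_j<2\mu^9$. Except on an event of probability $p_{k-1}(\mu)+me^{-cN}$, we have $b_j(\mu)\le\mu$ and $\xi_j\le3\mu$ for all $j<k$. Then level $j$ is $4\mu$-young at all times $t<\vartheta_j$ assigned to it. By Lemma~\ref{lem:young} these times contribute at most $Cm\mu\log(1/\mu)$ in mean, altogether. Markov's inequality now gives \eqref{eq:cascade}.

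Since $p_0=0$, iteration yields $p_k(\lambda)\le Cm^3\lambda^{1/3}$. By Cauchy--Schwarz, $\E b_k(\lambda)\le\lambda+Cm^{3/2}\lambda^{1/6}$. Take $2\lambda^9=r$. The claim is trivial when $r$ is not small.
\end{proof}

\subsection{First results for the L\'evy transformation}\label{sec:first}

For any fixed $p$, w.o.p.
\begin{equation}\label{eq:mod}
 |\beta^k_t-\beta^k_{t'}|\le\log m\,\bigl(|t-t'|\vee m^{-p}\bigr)^{1/2}
 \qquad(k\le m,\ t,t'\le2m).
\end{equation}
A \emph{$\delta$-sweep} of level $j$ is an interval that begins and ends at zeros of $\beta^j$, on which $Z_j\ge2\delta$ and $\beta^j$ visits both $2\delta$ and $-2\delta$. A probe of size $\delta$ may begin at the end of a sweep, and a probe under way at that time is over before the next sweep ends. So $N+1$ successive sweeps force $N$ completed probes.

\begin{lemma}\label{lem:sweep}
There is an absolute constant $C_0$ with the following property. Fix $p$, and let $m^{-p}\le r\le1$ and $\log m\le D\le m$. W.o.p., for all $j<m$, every subinterval of $[0,m]$ on which $K_j(\cdot,r)\le D$ and $L^j$ increases by at least $r$ contains an $rD^{-C_0}$-sweep of level $j$.
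\end{lemma}

\begin{proof}
Put $\delta=rD^{-C_0}$ and $\tau=r^2/\log^8m$, so that $\delta/\sqrt\tau\le D^{4-C_0}$. Let $S$ be a stopping time with $\beta^j_S=0$ and $K_j(S,r)\le D$. Delete the levels below $j$ that are farther than $r$ from zero at time $S$. With conditional probability $1-o(1)$ none of them vanishes in $[S,S+2\tau]$. Until one does, the remaining levels up to $j$ agree, up to constant signs, with a chain of at most $D+1$ levels.

With probability above $4/5$, $L^j$ gains at least $\sqrt\tau/4$ in $[S,S+\tau]$. By Lemma~\ref{lem:sep} and scaling, if $C_0$ is large, then with probability at least $1/2$ this interval contains a zero of $\beta^j$ with $Z_j\ge6\delta$. From there, with probability bounded below, $\beta^j$ visits $2\delta,-2\delta,0$ within time $\tau$ without leaving $[-3\delta,3\delta]$. Thus the trial $[S,S+2\tau]$ contains a sweep with conditional probability at least $c$.

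Make successive trials, each beginning at the first zero of $\beta^j$ after the preceding one has ended. There are polynomially many in $[0,m]$. So w.o.p.\ no $\log^2m$ consecutive trials with $K_j(S,r)\le D$ all fail. All the local time is collected in trials, and by \eqref{eq:mod} each collects at most $3r/\log^3m$. The claim follows.
\end{proof}

Call a negative power $\sigma$ of $m$ \emph{available} if there are $\delta\le1/2$ and $N\ge\sqrt m$ with $\delta\sqrt N\ge\sigma$ such that, w.o.p., for all $j<m$ and $t\le m$,
\[
 L^j_t\ge\log^{-2}m\quad\text{implies}\quad\vartheta_j\le t .
\]
Let $\alpha\ge2\log^{-2}m$ and $w(y)=(|y|/\alpha-1)_+\wedge1$. For a Lipschitz probability density $\varphi$ supported in $[-1,1]$, put
\[
 M(t,r,\varphi)=\sum_{k=1}^m w(\beta^{k-1}_t)\,\varphi(h^k_t\beta^k_t/r).
\]
We omit $\varphi$ when it is the function $(1-|y|)_+$.

\begin{lemma}\label{lem:comp}
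Let $\sigma$ be available, fix $a<b$ and $\eps,p>0$, and let $m^{-p}\le r'\le r\le\sigma m^{-\eps}$. Write $\bar M(t)=(r'/r)M(t,r)$. Then, uniformly in $t\in[a,b]$,
\begin{equation}\label{eq:comp}
 |M(t,r')-\bar M(t)|\prec1+\sqrt{\bar M(t)}+\frac r\sigma\bar M(t).
\end{equation}
The same holds for $M(t,r',\varphi)$ outside a random set of times of measure at most $m^{-p}$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an independent exponential time of mean one, and let $\mathcal X_k$ be generated by $\beta^0_\zeta,\dots,\beta^{k-1}_\zeta$. Apply Lemma~\ref{lem:probe} at level $k-1$ with $\tau=1$. Given $\vartheta_{k-1}\le\zeta$, the variable $\xi$ has density $g$ and is independent of the outline up to $\zeta$. By \eqref{eq:shift},
\[
 \P(\beta^k_\zeta\in dy,\ \vartheta_{k-1}\le\zeta\mid\mathcal X_k)=f_k(y)\,dy,
\]
where $f_k$ is a mixture, of mass at most one, of reflected translates of $g$. By \eqref{eq:g} with $R=\log m$,
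\[
 |f_k(y)-f_k(0)|\le C\frac{r\log m}\sigma f_k(0)+m^{-1}\qquad(|y|\le r).
\]

The $k$th term of $M(\zeta,r',\varphi)$ is bounded, nonnegative and $\mathcal X_{k+1}$-measurable. It vanishes unless $L^{k-1}_\zeta=|\beta^{k-1}_\zeta|-\beta^k_\zeta\ge\log^{-2}m$. So its mean on $\{\vartheta_{k-1}>\zeta\}$ is smaller than any power of $m$. Put $V=\sum_kw(\beta^{k-1}_\zeta)f_k(0)$. W.o.p.\ the conditional means of the terms, given the $\mathcal X_k$, add up to
\[
 r'V\bigl(1+O(r\sigma^{-1}\log m)\bigr)+O(1).
\]

By Freedman's inequality \cite{F}, a martingale with increments bounded by $C$ exceeds $x$ in absolute value, while its conditional variances add up to at most $v$, with probability at most $2e^{-x^2/(2v+2Cx)}$. Using dyadic values of $v$ we get
\[
 |M(\zeta,r',\varphi)-r'V|\prec1+\sqrt{r'V}+\frac r\sigma r'V .
\]
This applies to $M(\zeta,r)$ as well, and in particular $rV\prec1+M(\zeta,r)$. Eliminating $V$ gives the claimed inequality at time $\zeta$.

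By Fubini's theorem and Markov's inequality, w.o.p.\ the set of $t\in[a,b]$ where it fails has measure below any prescribed power of $m$. Finally, $M(t,r)$ and $M(t,r')$ are Lipschitz functions of $(\beta^k_t)_{k\le m}$ with polynomial constants. So \eqref{eq:mod} extends \eqref{eq:comp} to all $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Take $\alpha=2\log^{-2}m$. Let $e_k$ be the sign of $\beta^k$ when $|\beta^k|$ first reaches $3\alpha$. W.o.p.\ this happens before time one for all $k\le m$. If $k\ge1$, $e_k=-1$ and $|\beta^k_1|\le\alpha$, then $L^{k-1}_1=-\min_{[0,1]}\beta^k\ge3\alpha$, and so $w(\beta^{k-1}_1)=1$.

The sign $e_k$ is fair and independent of $|\beta^k|$, which determines all higher levels. Read in decreasing order of $k$, the signs of the levels with $|\beta^k_1|\le r'/2$ are therefore fair coin tosses. Hence $K_m(1,r'/2)\prec1+M(1,r')$. In the setting of Lemma~\ref{lem:comp} this gives
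\begin{equation}\label{eq:step}
 K_m(1,r'/2)\prec1+\frac{r'}rK_{m+1}(1,r).
\end{equation}

Let $U(\gamma)$ be the statement $K_m(1,m^{-\gamma})\prec1$. By Lemma~\ref{lem:sweep} with $r=1/m$ and $D=m$, the scale $m^{-C_0-1}$ is available. Then \eqref{eq:step} and $K_{m+1}\le m+1$ give $U(C_0+3)$.

Assume $U(\gamma)$ for some $\gamma>1$, and let $\eps$ be small. By scaling, a union bound over a time grid, and \eqref{eq:mod}, w.o.p.
\[
 K_m(t,m^{-\gamma-\eps})\le m^\eps\qquad\text{for all }t\in[m^{-\eps},m].
\]
The local times at time $m^{-\eps}$ are w.o.p.\ below $\frac12\log^{-2}m$. So Lemma~\ref{lem:sweep} allows $\delta=m^{-\gamma-(C_0+1)\eps}$ and $N=\lceil m^\gamma\rceil$. Thus $\sigma=m^{-\gamma/2-(C_0+1)\eps}$ is available.

Split the levels into blocks of length $\lfloor\sqrt m\rfloor$. By stationarity and $U(\gamma)$, we have $K_{m+1}(1,m^{-\gamma/2})\prec\sqrt m$. Use \eqref{eq:step} with $r=\sigma m^{-\eps}$ and $r'=2m^{-(\gamma+1)/2}$. Since $\eps$ is arbitrary, $U((\gamma+1)/2)$ follows.

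Therefore $U(\gamma)$ holds for all $\gamma>1$, and
\begin{equation}\label{eq:avail}
 m^{-1/2-\eps}\text{ is available for every }\eps>0.
\end{equation}
The proposition is trivial for $r\ge n^{-\eps/2}$, and by monotonicity we may assume $r\ge1/n$. For dyadic $r$ between these bounds, apply $U(\gamma)$ with $\gamma$ close to one to blocks of length of order $r^{-1/\gamma}$. Scaling, a time grid and \eqref{eq:mod} finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Z}}\label{sec:Z}

Assume $\eps\le1/2$, take $\alpha=1$, and put
\[
 \rho_m(t,r)=\frac{M(t,r)}{mr},\qquad m_i=2^{\lceil(1+\eps)i\rceil},\qquad
 \Delta_i=\max_{a\le t\le b}|\rho_{m_i}(t,2^{-i-1})-\rho_{m_i}(t,2^{-i})| .
\]
Proposition~\ref{prop:count} gives $\rho_{m_i}(t,2^{-i})\prec1$. By \eqref{eq:avail} we may use Lemma~\ref{lem:comp} with $\sigma=m_i^{-3/5}$. Since also $\Delta_i\le2^{i+1}$, we get $\E\Delta_i\le C2^{-ci}$ with $c=c(\eps)>0$.

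Let $\Delta_i^*=\sup_{q\ge1}q^{-1}\sum_{l<q}\Delta_i\circ\T^{lm_i}$. By the maximal ergodic inequality, $\P(\Delta_i^*>2^{-ci/2})\le C2^{-ci/2}$. Hence $\sum_i\Delta_i^*<\infty$ almost surely. For $i\le I$, the function $\rho_{m_I}$ is the average of the $\rho_{m_i}\circ\T^{lm_i}$ over $l<m_I/m_i$. Therefore
\begin{equation}\label{eq:tel}
 \max_{a\le t\le b}|\rho_{m_I}(t,2^{-I})-\rho_{m_I}(t,2^{-i_0})|\le\sum_{i\ge i_0}\Delta_i^*\qquad(I\ge i_0).
\end{equation}

The map $\T$ is ergodic \cite[Theorem~1.1]{Ling}. For fixed $r$, the ergodic theorem for $C[a,b]$-valued variables shows that $\rho_m(t,r)\to\E\rho_1(t,r)$ uniformly on $[a,b]$, almost surely. The pair $(|\beta_t|,\beta^1_t)$ has the density
\[
 \frac{2(2x-y)}{\sqrt{2\pi t^3}}\,e^{-(2x-y)^2/(2t)},\qquad x>y\vee0 .
\]
So the limit is at least some $c_1>0$ that does not depend on $t\in[a,b]$ or $r\le1$. Choosing $i_0$ large in \eqref{eq:tel}, we find that almost surely
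\[
 \min_{a\le t\le b}\rho_{m_I}(t,2^{-I})\ge c_1/2\qquad\text{for all large }I.
\]
In particular $Z_{m_I+1}\le2^{-I}$ on $[a,b]$.

Now use the last part of Lemma~\ref{lem:comp} with $r=r'=2^{-I}$, once with $\varphi$ supported in $[0,1]$ and once with $\varphi$ supported in $[-1,0]$. For every $p$ and all large $I$, both $u_{m_I+1}$ and $v_{m_I+1}$ are at most $2^{-I}$ outside a set of times of measure $2m_I^{-p}$. Since $Z_n$ and $G_n$ are nonincreasing in $n$, and $m_{I+1}\le4m_I$, the upper bounds follow.

For the lower bound, $\P(Z_n(a)\le n^{-1-\eps/2})\le Cn^{-\eps/2}$. Apply the Borel--Cantelli lemma along the powers of two and use monotonicity.\qed

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
By the Brownian small ball estimate, almost surely for large $n$ the range of $\beta$ on every subinterval of $[a,b]$ of length $n^{-2+3\eps}$ exceeds $n^{-1+\eps}$. If such an interval had no zero of a level below $n$, then $G_n>n^{-1+\eps}$ on all of it. This contradicts Theorem~\ref{thm:Z} with $p=3$. The lower bound follows from $\max Z_n\ge n^{-1-\eps}$ and \eqref{eq:mod}.
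\end{proof}

\subsection{Proof of Proposition~\ref{prop:cover}}

For $0<\eta<1/4$ put $A=10/\eta$ and
\[
 F(u,v)=\min\bigl\{\sqrt{uv},\ A(u\wedge v)^{1-\eta}(u+v)^\eta\bigr\}.
\]
This function is symmetric, nondecreasing in each variable and homogeneous of degree one, and $F\ge u\wedge v$. A $k$-piece beginning at $S$ has \emph{weight} $F(u_k(S),v_k(S))$.

In suitable coordinates, a $k$-piece with finite gap lasts until a Brownian motion started at $x$ leaves $(0,\ell)$, and level $k$ vanishes at a fixed position $z$. Let $F^*(z)$ be the expected total weight of the children. If $z\notin(0,\ell)$, then $F^*(z)=F(x,\ell-x)$.

Otherwise the runs have size $p=z\wedge(\ell-z)$. Suppose $p<\ell/2$. A run is followed with probability $1/2$ by a child of weight $F(p,\ell-2p)$. That child returns to $z$ with probability $(\ell-2p)/(\ell-p)$. So once $z$ is hit, the mean number of such children is $(\ell-p)/\ell$. For $x<z<\ell$ this gives
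\[
 F^*(z)=F(x,z-x)+\frac xz\,\frac{\ell-p}\ell\,F(p,\ell-2p),
\]
which is also correct for $p=\ell/2$. The symmetric formula holds for $0<z\le x$.

\begin{lemma}\label{lem:weight}
There are $q<1$ and $C$, depending only on $\eta$, such that
\[
 \frac1\ell\int_0^\ell F^*(z)\,dz\le qF(x,\ell-x),\qquad F^*\le CF(x,\ell-x).
\]
\end{lemma}

\begin{proof}
We may take $\ell=1$ and $x\le1/2$. Put $y=1-x$. Pairing $z=p$ with $z=1-p$ gives
\[
 \int_0^1F^*=\int_0^yF(x,v)\,dv+\int_0^xF(u,y)\,du+\int_0^{1/2}\Bigl(1\wedge\frac xp\Bigr)F(p,1-2p)\,dp .
\]
First use $F\le\sqrt{uv}$. The first two integrals add up to at most $\frac23\sqrt{xy}$. We have
\[
 \int_0^{1/2}\Bigl(1\wedge\frac xp\Bigr)^2dp=2xy,\qquad\int_0^{1/2}p(1-2p)\,dp=\frac1{24},
\]
so by Cauchy--Schwarz the third is at most $\sqrt{xy/12}$. Since $\frac23+\frac1{\sqrt{12}}<1$, this settles the case $F(x,y)=\sqrt{xy}$.

In the other case $F(x,y)=Ax^{1-\eta}$ and $x\le A^{-2}$. The three integrals are then at most $F(x,y)/(1+\eta)$, $xF(x,y)$ and $\sqrt2\,x$. It remains to note that $(1+\eta)^{-1}+A^{-2}+\sqrt2/A<1$.

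Finally, $z$ is hit with probability at most $1\wedge(x/p)$, and $F(p,1-2p)\le Ap^{1-\eta}$. So $F^*\le F(x,y)+Ax^{1-\eta}\le(1+2A)F(x,y)$.
\end{proof}

\emph{Step 1: reduction to a first moment.}
We may assume $\sqrt\tau>n^{-1+\eps}$, since otherwise the proposition is trivial. Set $\eta=\eps/600$ and $k_0=\lceil n^\eps/\sqrt\tau\rceil$. For $k_0\le k\le n$ set
\[
 \ell_k=\frac{n^\eps}k,\qquad\delta_k=\frac{n^{-C_0\eps}}k,\qquad
 N=\lceil n^{(2C_0+6)\eps}\rceil,\qquad\lambda_k=\frac{N+1}k .
\]
Then $\ell_k\le\sqrt\tau$, $\ell_k<\lambda_k$, $2N\delta_k\le\lambda_k$ and $\delta_k\sqrt N\ge n^{2\eps}\ell_k$.

A $k$-piece is \emph{admissible} if $G_i\le\ell_i$ on it for $k_0\le i\le k$. For $k>k_0$ the parent of an admissible $k$-piece is admissible. The times considered in the proposition lie in admissible $n$-pieces.

Let $\Omega_n$ be the event on which Proposition~\ref{prop:count} holds with $\eps/2$, and Lemma~\ref{lem:sweep} holds with $m=n$, $D=n^\eps$ and $r=1/k$ for all $k\le n$. It has overwhelming probability.

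Start the construction at a stopping time $S_0\in[a,b+1]$. We shall prove that on $\{\P(\Omega_n^c\mid\F_{S_0})\le n^{-20}\}$,
\begin{equation}\label{eq:first}
 \E\bigl[\text{time in admissible $n$-pieces during }[S_0,S_0+\tau]\bigm|\F_{S_0}\bigr]\le\mu:=n^{-1+C\eps}\sqrt\tau .
\end{equation}
This suffices. By Doob's inequality, $\sup_t\P(\Omega_n^c\mid\F_t)\le n^{-20}$ w.o.p. Restart the construction whenever the accumulated time passes a multiple of $2\mu$. These restarts lie in $n$-pieces, so they do not change the later pieces. By \eqref{eq:first}, each further multiple is passed before $s+\tau$ with conditional probability at most $1/2$. So w.o.p.\ the total is at most $2\mu\log^2n$.

From now on we condition on $\F_{S_0}$ and count time from $S_0$, obtaining a chain $Y$ started at some $x$. The bound of Proposition~\ref{prop:count} holds for $x$, because $\Omega_n$ has positive conditional probability. Let
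\[
 \Phi_k=\E\sum e^{-S/\tau}F(u_k(S),v_k(S)),
\]
where the sum is over the beginnings $S$ of the admissible $k$-pieces. A piece has mean duration $uv\le(u+v)F(u,v)$. So the left side of \eqref{eq:first} is at most $e\ell_n\Phi_n$, and we must show
\begin{equation}\label{eq:Phi}
 \Phi_n\le n^{C\eps}\sqrt\tau .
\end{equation}

\emph{Step 2: pieces with a nearly uniform cut.}
Fix $k_0\le k<n$. At each level $j<k$ take $N$ probes of size $\delta_k$. A zero of $Y^j$ with $Z_j>0$ lies in a run of level at most $j$. We let a probe begin only if that run needs a further displacement of at least $2\delta_k$ in order to end. Then every probe lies inside one run. Consequently the runs of level at most $j$, the $(j+1)$-pieces, and this extra condition can all be read from the outline.

The end of a $\delta_k$-sweep meets the condition. Indeed, the run in progress either has level $j$ and size at least $2\delta_k$, or has a lower level and has survived the whole sweep. Hence, on $\Omega_n$ and for $t\le H:=\tau\log^2n$,
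\begin{equation}\label{eq:armed}
 L^j_t\ge\lambda_k\quad\text{implies}\quad\vartheta_j\le t .
\end{equation}

An admissible $k$-piece beginning at $S$ has \emph{source} $j$ if $\vartheta_j\le S$, $\xi_j\le\lambda_k$, and
\begin{equation}\label{eq:far}
 |\bar Y^l|>4\lambda_k\quad\text{along the outline up to $S$, for all }j<l<k.
\end{equation}
These conditions imply $|Y^l|>2\lambda_k$ on $[0,S]$ for $j<l<k$. In particular a piece has at most one source. Since $\lambda_k>\ell_k$, these levels do not cut the piece.

On $\{\xi_j\le\lambda_k\}$, the pieces with source $j$ are therefore exactly the $(j+1)$-pieces that begin after $\vartheta_j$, satisfy \eqref{eq:far}, and have $G_{j+1}\le\ell_k$ and $G_i\le\ell_i$ for $k_0\le i\le j$. This list, together with the weights of its members, is a function of the outline. By \eqref{eq:shift}, level $k$ cuts a member at $z=z_0\pm\xi_j$, where $z_0$ and the sign are also functions of the outline.

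Put $\tilde g=g\I_{[0,\lambda_k]}$. For a member of weight $F$, the function $F^*-F$ vanishes outside an interval of length at most $\ell_k$. Use \eqref{eq:g} with $R=\log n$. On the corresponding interval, $\tilde g$ is constant up to a factor $1+O(n^{-\eps})$ and an additive error smaller than any power of $n$. By Lemma~\ref{lem:weight}, for large $n$,
\[
 \int F^*(z_0\pm y)\,\tilde g(y)\,dy\le(1+n^{-2})\,F\int\tilde g(y)\,dy .
\]
The discount $e^{-S/\tau}$ is $e^{-d/\tau}$ times a function of the outline. We apply the strong Markov property at $S$, and then Lemma~\ref{lem:probe}. It follows that replacing the pieces with a source by their children multiplies their contribution to $\Phi_k$ by at most $1+n^{-2}$.

\emph{Step 3: the other pieces.}
A child that begins together with its parent weighs no more than the parent. Apart from the one beginning at time zero, each admissible $k_0$-piece begins at the end of a run. So does each remaining child.

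Suppose that run has level $k$ and size $p$. Then the piece has weight at most $A(p\wedge\sqrt\tau)^{1-\eta}$. Discounted from its beginning, the local time collected in the run has mean $\nu^{-1}\tanh\nu p\ge(p\wedge\sqrt\tau)/2$, where $\nu=\sqrt{2/\tau}$. Also $Z_k=p$ at all zeros of $Y^k$ in the run.

Let $B_k=[0,\infty)$ for $k<k_0$. For $k\ge k_0$ let $B_k$ be the union of the admissible $k$-pieces without a source. Together with Step~2, these observations give
\[
 \Phi_n\le2\sqrt\tau+4A\sum_{k<n}\E\int_{B_k}e^{-t/\tau}\bigl(Z_k(t)\wedge\sqrt\tau\bigr)^{-\eta}\,dL^k_t .
\]
Apply Lemma~\ref{lem:sep} on unit time intervals and to dyadic ranges of $Z_k$. The times with $Z_k\le n^{-600}$ contribute $O(n^{-2})$ to the sum. At all other times $(Z_k\wedge\sqrt\tau)^{-\eta}\le n^\eps$. So \eqref{eq:Phi} follows once we show
\begin{equation}\label{eq:B}
 \sum_{k<n}\E\int_{B_k}e^{-t/\tau}\,dL^k_t\le n^{C\eps}\sqrt\tau .
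\end{equation}

A term with $k<k_0$ equals $\nu^{-1}e^{-\nu|x_k|}$. At most $n^{2\eps}$ of these levels have $|x_k|\le\sqrt\tau\log^2n$. So their sum obeys \eqref{eq:B}.

For $k\ge k_0$ we may discard the times after $H$. By Cauchy--Schwarz we may also work on the event that $\Omega_n$ holds and $\xi_j\le\lambda_k$ for all $j$ and $k$. Consider an admissible $k$-piece without a source, beginning at $S\le H$. Let $j<k$ be the highest level that has been within $5\lambda_k$ of zero by time $S$. It exists because $G_k(S)\le\ell_k$.

Condition \eqref{eq:far} holds for this $j$. Since $j$ is not a source, $S<\vartheta_j$, and so $L^j_S<\lambda_k$ by \eqref{eq:armed}. Throughout the piece, level $j$ is therefore $5\lambda_{j\vee k_0}$-young, and no level between $j$ and $k$ has ever vanished. Up to negligible terms, the remaining part of \eqref{eq:B} is thus at most
\[
 \sum_{j<n}\E\int_0^H\I\{j\text{ is $5\lambda_{j\vee k_0}$-young}\}\,d\hat L^j .
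\]

Put $r=5\lambda_{k_0}+\sqrt\tau\log^2n\le n^{C\eps}\sqrt\tau$. By Lemma~\ref{lem:young}, the levels with $|x_j|>r$ are negligible, and every other level contributes at most $C\lambda_{j\vee k_0}\log n$. For $k\ge k_0$, at most $n^\eps(1+2kr)$ levels $j<2k\wedge n$ have $|x_j|\le r$. Moreover $\lambda_k(1+2kr)\le n^{C\eps}\sqrt\tau$. Summing over $k=2^ik_0\le n$ proves \eqref{eq:B}, and with it the proposition.\qed

\subsection{Proof of Theorem~\ref{thm:X}}

\begin{proof}[Proof of the upper bound]
Let $\eps$ be small and $q=\lceil n^\eps\rceil$. Put $\tau_i=q^{-i}$ for $0\le i\le I=\lceil2/\eps\rceil$, and
\[
 \omega_i=\sup\Bigl\{\frac{|X_n(t)-X_n(s)|}{\sqrt{t-s}}:a\le s<t\le b,\ t-s\le\tau_i\Bigr\}.
\]
Since $|h^n|\le1$, we have $\omega_I\le1/n$.

Fix $i<I$. Divide $[a,b]$ into windows of length $\tau_{i+1}$ and a remainder. In each window start the construction of runs of level below $n$ afresh, and stop it at the end of the window.

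Consider a run of level $k$ beginning at $R$, and reflect the path after $R$, as in \cite{P13}. This preserves the conditional law given $\F_R$. During the run the lower levels keep their signs, $\beta^k$ changes sign, and the higher levels are unchanged. The end of the run is unchanged too. So the integral of $h^n$ over the run, stopped at the end of the window, is conditionally symmetric given $\F_R$.

Let $J$ be a union of at most $q$ consecutive windows, and let $W_1,W_2,\dots$ be these integrals for the runs in $J$, in chronological order. Since $\cosh x\le e^{x^2/2}$, the partial products of the variables $\exp(\theta W_l-\theta^2W_l^2/2)$ form a supermartingale. This gives the self-normalized bound of \cite{dlP},
\[
 \P\Bigl(\Bigl|\sum W_l\Bigr|\ge\sqrt v\log n,\ \sum W_l^2\le v\Bigr)\le2e^{-(\log n)^2/2}.
\]
Using dyadic $v$, we get, w.o.p.\ for all such $J$,
\[
 \Bigl|\sum W_l\Bigr|\le2\log n\,\Bigl(\sum W_l^2\Bigr)^{1/2}+n^{-4}
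 \le2\log n\cdot\omega_{i+1}\sqrt{|J|}+n^{-4}.
\]

The rest of $J$ consists of $n$-pieces. By Theorem~\ref{thm:Z} with $p$ large, almost surely for large $n$, condition \eqref{eq:adm} fails on a subset of $[a,b]$ of measure at most $n^{-4}$. By Proposition~\ref{prop:cover} and the Borel--Cantelli lemma, the pieces in $J$ then have total length at most $qn^{-1+C\eps}\sqrt{\tau_{i+1}}+n^{-4}$.

An interval with length in $(\tau_{i+1},\tau_i]$ is the union of such a $J$, possibly empty, and two intervals of length at most $\tau_{i+1}$. Hence, almost surely for all large $n$,
\[
 \omega_i\le3\log n\cdot\omega_{i+1}+n^{-1+C'\eps}\qquad(i<I),
\]
with an absolute constant $C'$. As $I$ does not depend on $n$, eventually $\omega_0\le n^{-1+(C'+1)\eps}$. Intervals longer than one are split into boundedly many shorter ones. Since $\eps$ is arbitrary, (i) follows.
\end{proof}

\begin{proof}[Proof of the lower bound]
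Let $\delta=\sqrt\gamma/n$ and $\Delta=X_n(t)-X_n(s)$. After time $s$ take successive \emph{cells}. A cell begins as soon as $Z_n\ge2\delta$, and ends when $\beta$ has moved by $\delta$. The sign $h^n$ is constant on a cell. The values of the levels below $n$ at its end are determined by their values at its beginning and the exit side. As in Lemma~\ref{lem:probe}, the durations of the cells are therefore independent of the trajectory with the cells cut out. They are independent copies of $\delta^2$ times the exit time from $(-1,1)$.

Let $d_l^+$ and $d_l^-$ be the durations of the $l$th cell of each sign, completed by unused copies if necessary. Put $N=\lfloor(t-s)/(10\delta^2)\rfloor$, and let $E$ be the event that the first $N$ cells of each sign end before $t$.

Outside the cells $Z_n<2\delta$, so the time spent there during $[s,t]$ has mean at most $4n\delta\sqrt t$. If this time and $|\Delta|$ are both at most $(t-s)/4$, then the cells of each sign fill at least $(t-s)/8$ of $[s,t]$. By Markov's inequality and the law of large numbers,
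\[
 \P(|\Delta|\le\gamma/n,\ E^c)\le C_{s,t}\sqrt\gamma+o(1).
\]

Now condition on the cut trajectory, on the unordered pairs $\{d_l^+,d_l^-\}$ for $l\le N$, and on all other durations. This determines whether $E$ holds. On $E$, the variable $\Delta$ is a constant plus $\sum_{l\le N}\pm|d_l^+-d_l^-|$, with independent fair signs. With probability tending to one, at least $cN$ of these coefficients exceed $\delta^2$.

By Erd\H os's form of the Littlewood--Offord inequality \cite{E}, such a sum lies in a given interval of length $\delta^2$ with probability at most $C/\sqrt N$. Thus
\[
 \P(|\Delta|\le\gamma/n,\ E)\le\frac C{\sqrt N}\Bigl(1+\frac\gamma{n\delta^2}\Bigr)+o(1)\le C_{s,t}\sqrt\gamma+o(1),
\]
which proves (ii).
\end{proof}

\end{document}
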